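\documentclass[11pt]{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\li}{\ell_{\infty}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title[Failure of Theorems A and B]{Failure of Cartan's Theorems A and B on
Banach spaces containing $\ell_{\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Banach space containing a copy of $\li$; for instance
$L_{\infty}[0,1]$ or $B(\ell_2)$. Then $H^{1}(\Omega,\Hol)\neq0$ for every
nonempty open set $\Omega\subset X$, including $X$ itself, and $X$ carries a
holomorphic line bundle which is real analytically trivial but has no nonzero
holomorphic section. Moreover, the ideal sheaf of a point of $\li$ is not
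cohesive. This answers a question of Lempert and Patyi.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of complex analysis on a Banach space $X$ is to decide when
local holomorphic data can be assembled into global ones. For $X$ finite
dimensional the answer is given by Cartan's Theorems A and B. If
$\Omega\subset X$ is open and pseudoconvex, the first of these implies that
every holomorphic line bundle on $\Omega$ is generated by its global sections,
and the second that $H^{q}(\Omega,\Hol)=0$ for $q\geq1$. In particular, an
equation $\db u=f$, with $f$ a $(0,1)$-form, is solvable on $\Omega$ as soon as
it is solvable near each point.

\medskip

In infinite dimensions even local solvability can fail, by examples of
Coeur\'{e} (see \cite{L1}) and Patyi \cite{P1}. The passage from local to
global, however, has been established in great generality. After solving the
$\db$-equation on balls of $\ell_{1}$ in \cite{L1}, Lempert proved in \cite{L2}
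that if $X$ has a countable unconditional basis, then $H^{q}(\Omega,\Hol)=0$ for
all pseudoconvex open $\Omega\subset X$ and all $q\geq1$. Lempert and Patyi
\cite{LP} extended this to the \textit{cohesive} sheaves, their substitute for
coherent sheaves, and deduced that holomorphic functions extend from direct
submanifolds. Patyi \cite{P2} then showed that $H^{q}(X,\Hol)=0$ for every
separable $X$ with the bounded approximation property; for pseudoconvex subsets
of such spaces see \cite{P3}.

\medskip

These vanishing theorems all use a basis, or finite rank operators, to reduce
matters to finite dimensions. Without such a reduction some of their
consequences are false. Josefson \cite{J} gave a counterexample to the Levi
problem in $c_{0}(\Gamma)$, $\Gamma$ uncountable, where entire functions depend
on only countably many coordinates. In $\li$, Dineen \cite{D} proved that every
entire function is bounded on the sequence of unit vectors, so that extension
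from this discrete submanifold fails. Lempert and Patyi ask in
\cite[10.5]{LP} for the reason. Can cohesive sheaves, possibly even the sheaves
of germs of Banach valued holomorphic maps, have nonzero higher cohomology? Or
is it merely that ideal sheaves of direct submanifolds need not be cohesive? We
show that both things happen in $\li$, and that the first happens for $\Hol$
itself on every nonempty open set. We know of no earlier result deciding whether
$H^{1}(\li,\Hol)$ vanishes.

\medskip

Our construction adapts an idea from real approximation theory. Azagra, Fry and
Keener \cite{AFK} glue local polynomials by an analytic version of Fry's
\textit{sup-partitions of unity} \cite{F}. Their cutoffs are made from
Gaussians, extend holomorphically to a common strip, and are not required to sum
to one: what matters is that near any point all but a few are negligible. We
glue polynomials of increasing degree in this way on $\li$, which has no smooth
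partitions of unity, and we choose them so that no single polynomial can replace
them. A local form of Dineen's theorem then excludes a global solution. Our
results are the following.

\begin{theorem}\label{form}
There is a real analytic, $\db$-closed $(0,1)$-form $f$ on $\li$ with these
properties.
\begin{enumerate}
\item For every nonempty separable set $Y\subset\li$, the equation $\db u=f$
has a real analytic solution on $\{x:\operatorname{dist}(x,Y)<1\}$.
\item On any ball of radius $10^{7}$, the only $C^{1}$ solution of $\db s=sf$
is $s=0$. In particular, $\db u=f$ has no $C^{1}$ solution on such a ball.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{AB}
Let $X$ be a complex Banach space with a subspace isomorphic to $\li$.
\begin{enumerate}
\item For every nonempty open $\Omega\subset X$, the image of the restriction
map $H^{1}(X,\Hol)\rightarrow H^{1}(\Omega,\Hol)$ has dimension at least
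$2^{\aleph_{0}}$.
\item For every $\varepsilon>0$ there is a holomorphic line bundle $L$ on $X$,
trivial as a real analytic bundle, such that no power $L^{j}$,
$j\in\mathbb{Z}\setminus\{0\}$, has a nonzero holomorphic section over any ball
of radius $\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ideal}
The ideal sheaf of a point of $\li$ is not cohesive.
\end{theorem}

Theorem \ref{AB} gives the exact range of Lempert's vanishing theorem among
sequence spaces. By a \textit{Banach sequence space} we mean a Banach space $X$
of complex sequences, containing the unit vectors, such that if $x\in X$ and
$|y_{j}|\leq|x_{j}|$ for all $j$, then $y\in X$ and $\|y\|\leq\|x\|$.

\begin{corollary}\label{seq}
For a Banach sequence space $X$ the following are equivalent:
\textup{(a)} $X$ is separable; \textup{(b)} $H^{q}(\Omega,\Hol)=0$ for all
pseudoconvex open $\Omega\subset X$ and all $q\geq1$; \textup{(c)}
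$H^{1}(\Omega,\Hol)=0$ for some nonempty open $\Omega\subset X$.
\end{corollary}

We do not decide whether $H^{q}(\li,\Hol)$ vanishes for $q\geq2$, nor whether
$H^{1}(X,\Hol)$ can be nonzero for a separable $X$.

\medskip

\noindent All Banach spaces are complex, $B_{r}(x)$ is the open ball of radius
$r$ about $x$, and $\Hol$ is the sheaf of germs of holomorphic functions. The
unit vectors of $\li$ are written $e_{k}$, and infinite sums of disjointly
supported vectors of $\li$ are taken coordinatewise. Polynomials are continuous.
A $(0,1)$-\textit{form} is a map into the space of continuous conjugate linear
functionals. For a Fr\'{e}chet $C^{1}$ function $u$ we put
\[
\db u(x)\xi=\tfrac{1}{2}\bigl(u^{\prime}(x)\xi+i\,u^{\prime}(x)(i\xi)\bigr),
\]
so that $u$ is holomorphic exactly when $\db u=0$. An open set is
\textit{pseudoconvex} if its finite dimensional affine sections are. The
elementary facts on holomorphic maps which we use are in \cite{M}.

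\medskip

\noindent We identify the complexification of the real space underlying $\li$
with $\li\times\li$, in which $\li$ sits as the set of pairs
$(x,\overline{x})$. If $\widetilde{u}$ is holomorphic on an open subset of
$\li\times\li$, then $u(x)=\widetilde{u}(x,\overline{x})$ is real analytic where
defined. By the Cauchy estimates, a locally uniformly convergent series of such
functions $\widetilde{u}$ may be differentiated term by term.

\section{Main Results}

\subsection{The polynomials $T_{v}$}

Fix an integer $k_{0}\geq e^{12}$ so large that for all $k\geq k_{0}$,
\begin{equation}\label{k0}
(2k^{4}+1)(k^{10k}+1)\leq k^{11k}\qquad\text{and}\qquad k^{22k}e^{-k^{2}/8}<1.
\end{equation}
Divide $\mathbb{N}$ into consecutive intervals $\Delta_{k}$ of length $k^{10}$,
$k\geq k_{0}$, and let $E_{k}\subset\li$ consist of the vectors supported in
$\Delta_{k}$. For $x\in\li$ and $v\in E_{k}$ put
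\[
\langle x,v\rangle=k^{-10}\sum_{j\in\Delta_{k}}x_{j}v_{j}.
\]
We call $v\in E_{k}$ a \textit{sign vector} if $v_{j}=\pm1$ for all
$j\in\Delta_{k}$. In that case $\langle v,v\rangle=1$ and
$|\langle x,v\rangle|\leq\|x\|$. Parts (1) and (2) of our first lemma are
standard in coding theory, the second being a form of the Johnson bound.

\begin{lemma}\label{code}
For each $k\geq k_{0}$ there are a set $V_{k}\subset E_{k}$ of at most $k^{11k}$
sign vectors, and numbers $c_{v}\in\{-1,1\}$, $v\in V_{k}$, with the following
properties:
\begin{enumerate}
\item $|\langle v,w\rangle|\leq1/(2k^{4})$ for distinct $v,w\in V_{k}$.
\item If $\|x\|\leq k$, then the set
$\N_{k}(x)=\{v\in V_{k}:|\langle x,v\rangle|\geq1/k\}$ has at most $2k^{4}$
elements.
\item If $\N\subset V_{k}$ has at most $2k^{4}$ elements, $P$ is a
$k$-homogeneous polynomial on $E_{k}$, and $\mu\in\C$, then
$|\mu c_{v}+P(v)|\geq|\mu|$ for some $v\in V_{k}\setminus\N$.
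\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} Choose $(2k^{4}+1)(k^{10k}+1)$ sign vectors
independently and uniformly at random. By Hoeffding's inequality, the
probability that a given pair violates the bound in (1) is at most
\[
2\exp\bigl(-\tfrac{1}{2}k^{10}(2k^{4})^{-2}\bigr)=2e^{-k^{2}/8}.
\]
There are fewer than $k^{22k}/2$ pairs, so by (\ref{k0}) there is a choice for
which no pair violates it. These vectors are distinct, and they form $V_{k}$.

For (2), let $l=|\N_{k}(x)|$, and choose $|\theta_{v}|=1$ with
$\theta_{v}\langle x,v\rangle\geq1/k$ for $v\in\N_{k}(x)$. With sums taken over
$\N_{k}(x)$, the Cauchy--Schwarz inequality and (1) give
\[
\frac{l^{2}}{k^{2}}\leq\Bigl|\Bigl\langle x,\sum_{v}\theta_{v}v\Bigr\rangle
\Bigr|^{2}\leq\|x\|^{2}\sum_{v,w}\theta_{v}\overline{\theta_{w}}\langle
v,w\rangle\leq k^{2}\Bigl(l+\frac{l^{2}}{2k^{4}}\Bigr),
\]
whence $l\leq2k^{4}$.

For (3), divide $V_{k}$ into $2k^{4}+1$ groups of $k^{10k}+1$ vectors. The
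$k$-th tensor power of $\mathbb{R}^{\Delta_{k}}$ has dimension $k^{10k}$, so for
each group $G$ there are real numbers $b_{v}$ with
\[
\sum_{v\in G}b_{v}v^{\otimes k}=0,\qquad\sum_{v\in G}|b_{v}|=1.
\]
Choose $c_{v}=\pm1$ so that $b_{v}c_{v}=|b_{v}|$. Given $\N$, $P$ and $\mu$,
take a group $G$ disjoint from $\N$. Since $P(v)$ is a linear function of
$v^{\otimes k}$, we have $\sum_{v\in G}b_{v}(\mu c_{v}+P(v))=\mu$, and (3)
follows. $\square$

\medskip

\noindent For the rest of the paper $\rho=2\cdot10^{6}$. The polynomials to be
glued are
\[
T_{v}(x)=c_{v}\,\rho^{-k}\langle x,v\rangle^{k},\qquad v\in V_{k},\ k\geq k_{0}.
\]

\subsection{The functions $\varphi_{v}$}

We want an analytic cutoff which switches $T_{v}$ off where
$\langle x,v\rangle$ is small, and leaves it almost unchanged where it is large.
As $V_{k}$ is very large, the cutoff should vanish to high order at the origin.
With $N=6k$, define the entire function
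\[
\nu_{k}(t)=1-e^{-Nt}\sum_{j<N}\frac{(Nt)^{j}}{j!}
=e^{-Nt}\sum_{j\geq N}\frac{(Nt)^{j}}{j!}.
\]

\begin{lemma}\label{cutoff}
Let $k\geq k_{0}$ and $w,w^{\prime}\in\C$.
\begin{enumerate}
\item If $|w|,|w^{\prime}|\leq1/k$, then $|\nu_{k}(ww^{\prime})|\leq k^{-11k}$.
\item If $|w-\overline{w^{\prime}}|\leq2$, then
$|w/\rho|^{k}\,|1-\nu_{k}(ww^{\prime})|\leq2^{-k}$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} For $|t|\leq1$ the second formula gives
$|\nu_{k}(t)|\leq e^{2N}|t|^{N}$. In the situation of (1) this is at most
$(e/k)^{12k}\leq k^{-11k}$, because $k\geq e^{12}$.

For (2), write $w=\alpha+\beta$ and $\overline{w^{\prime}}=\alpha-\beta$, so
that $|\beta|\leq1$. Then $t=ww^{\prime}$ satisfies
$\operatorname{Re}t=|\alpha|^{2}-|\beta|^{2}$ and
$|t|\leq|\alpha|^{2}+|\beta|^{2}$. Since
$\sum_{j<N}r^{j}/j!\leq2^{N}e^{r/2}$ for $r\geq0$, we obtain
\[
|1-\nu_{k}(t)|\leq2^{N}\exp\Bigl(-\frac{N}{2}|\alpha|^{2}+\frac{3N}{2}
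|\beta|^{2}\Bigr)\leq\bigl(64\,e^{9-3|\alpha|^{2}}\bigr)^{k}.
\]
Now $|w|\leq1+|\alpha|\leq e^{|\alpha|}$ and $|\alpha|-3|\alpha|^{2}\leq1/12$.
Therefore
\[
|w|^{k}|1-\nu_{k}(t)|\leq\bigl(64\,e^{9+1/12}\bigr)^{k}\leq10^{6k}
=(\rho/2)^{k}.\quad\square
\]

\medskip

\noindent For $v\in V_{k}$ put
\[
\widetilde{\varphi}_{v}(x,x^{\prime})=\nu_{k}\bigl(\langle x,v\rangle\langle
x^{\prime},v\rangle\bigr),\qquad
\varphi_{v}(x)=\widetilde{\varphi}_{v}(x,\overline{x}).
\]
The $\widetilde{\varphi}_{v}$ are entire on $\li\times\li$. By Lemma
\ref{cutoff} (2),
\begin{equation}\label{strip}
\bigl|T_{v}(x)\bigl(1-\widetilde{\varphi}_{v}(x,x^{\prime})\bigr)\bigr|
\leq2^{-k}\qquad\text{whenever }\|x-\overline{x^{\prime}}\|\leq2,
\end{equation}
that is, on a strip which depends neither on $v$ nor on $k$.

\subsection{The form $f$}

Define real analytic functions on $\li$ by
\[
g_{k}=\sum_{v\in V_{k}}T_{v}\varphi_{v},\qquad k\geq k_{0}.
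\]
We shall sum the forms $\db g_{k}$. To make the functions themselves summable
near a given point, we subtract from $g_{k}$ the few polynomials which are
switched on there.

Call a sequence $S=(S_{k})_{k\geq k_{0}}$ \textit{admissible} if
$S_{k}\subset V_{k}$ and $|S_{k}|\leq k^{6}$ for all $k$. For such $S$ put
\[
u_{k,S}=g_{k}-\sum_{v\in S_{k}}T_{v},\qquad
Y_{S}=\Bigl\{a\in\li:\lim_{k\rightarrow\infty}\max_{v\in V_{k}\setminus S_{k}}
|\langle a,v\rangle|=0\Bigr\}.
\]
Note that $g_{k}$ and $u_{k,S}$ depend only on the coordinates in $\Delta_{k}$.

\begin{lemma}\label{local}
Let $\lambda=(\lambda_{k})$ be a bounded sequence of complex numbers.
\begin{enumerate}
\item Every countable subset of $\li$ lies in $Y_{S}$ for some admissible $S$.
\item The series $f_{\lambda}=\sum_{k\geq k_{0}}\lambda_{k}\db g_{k}$ defines a
real analytic, $\db$-closed $(0,1)$-form on $\li$.
\item For admissible $S$, the series
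$u_{S}^{\lambda}=\sum_{k\geq k_{0}}\lambda_{k}u_{k,S}$ defines a real analytic
function on $Y_{S}+B_{1}(0)$, and $\db u_{S}^{\lambda}=f_{\lambda}$ there.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} Given $a_{1},a_{2},\ldots$ in $\li$, let $S_{k}$ be the
union of the sets $\N_{k}(a_{j})$ with $j\leq k$ and $\|a_{j}\|\leq k$. By Lemma
\ref{code} (2), $|S_{k}|\leq2k^{5}\leq k^{6}$. For each $j$ and all large $k$ we
have $|\langle a_{j},v\rangle|<1/k$ on $V_{k}\setminus S_{k}$. This proves (1).

Now let $S$ be admissible and $a\in Y_{S}$. The function $u_{k,S}$ has the
entire extension
\[
\widetilde{u}_{k,S}(x,x^{\prime})=\sum_{v\in S_{k}}T_{v}(x)\bigl(\widetilde
{\varphi}_{v}(x,x^{\prime})-1\bigr)+\sum_{v\in V_{k}\setminus S_{k}}
T_{v}(x)\widetilde{\varphi}_{v}(x,x^{\prime}).
\]
Take $k\geq\|a\|+1$ so large that $|\langle a,v\rangle|\leq1$ on
$V_{k}\setminus S_{k}$, and let
$(x,x^{\prime})\in B_{1}(a)\times B_{1}(\overline{a})$. Then (\ref{strip})
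applies. Also, for $v\notin S_{k}$ we have $|\langle x,v\rangle|\leq2$, and so
$|T_{v}(x)|\leq2^{-k}$. There are three kinds of terms.

\medskip

\textbf{Case 1:} $v\in S_{k}$. There are at most $k^{6}$ such terms, each of
modulus at most $2^{-k}$ by (\ref{strip}).

\medskip

\textbf{Case 2:} $v\in(\N_{k}(x)\cup\N_{k}(x^{\prime}))\setminus S_{k}$. By
Lemma \ref{code} (2) there are at most $4k^{4}$ such terms, and
$|T_{v}\widetilde{\varphi}_{v}|\leq|T_{v}|+|T_{v}(1-\widetilde{\varphi}_{v})|
\leq2\cdot2^{-k}$.

\medskip

\textbf{Case 3:} $v\notin S_{k}\cup\N_{k}(x)\cup\N_{k}(x^{\prime})$. There are
at most $k^{11k}$ such terms, each of modulus at most $2^{-k}k^{-11k}$ by Lemma
\ref{cutoff} (1).

\medskip

\noindent Altogether, for all large $k$,
\[
|\widetilde{u}_{k,S}|\leq(k^{6}+8k^{4}+1)\,2^{-k}\qquad\text{on }
B_{1}(a)\times B_{1}(\overline{a}).
\]
So $\sum\lambda_{k}\widetilde{u}_{k,S}$ converges uniformly on this set to a
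holomorphic function. It follows that $u_{S}^{\lambda}$ is real analytic on
$B_{1}(a)$ and may be differentiated term by term. As the $T_{v}$ are
holomorphic, $\db u_{k,S}=\db g_{k}$. Thus the series for $f_{\lambda}$
converges on $B_{1}(a)$ to $\db u_{S}^{\lambda}$, which is (3). By (1) the point
$a$ can be arbitrary, and (2) follows. $\square$

\subsection{Showing that $f$ has no global primitive}

The next lemma is where we need $\li$ rather than $c_{0}$. For entire functions
it is in substance Dineen's theorem \cite{D}, and the proof follows his gliding
hump method. We include it because we need the statement on a ball.

\begin{lemma}\label{dineen}
Let $F$ be holomorphic on $B_{R}(0)\subset\li$, and let $0<r<R$.
\begin{enumerate}
\item $F(\tau e_{k})\rightarrow F(0)$ as $k\rightarrow\infty$, uniformly for
$|\tau|\leq r$.
\item For every $\varepsilon>0$ and infinite $I\subset\mathbb{N}$ there is an
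infinite $I^{\prime}\subset I$ such that $|F(x)-F(0)|\leq\varepsilon$ whenever
$\|x\|\leq r$ and $x$ is supported in $I^{\prime}$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} First observe that (2) holds provided that
\begin{equation}\label{disj}
F(x_{j})\rightarrow F(0)\quad\text{whenever the }x_{j}\text{ have disjoint
supports and }\|x_{j}\|\leq r.
\end{equation}
Indeed, split $I$ into infinitely many infinite sets. If none of them could
serve as $I^{\prime}$, we would obtain a sequence violating (\ref{disj}).

Let $Q$ be an $m$-homogeneous polynomial, $m\geq1$, and let the $x_{j}$ be as in
(\ref{disj}). On the torus $|\omega_{1}|=\cdots=|\omega_{n}|=1$, the polynomial
$Q(\sum_{j\leq n}\omega_{j}x_{j})$ is bounded by $\|Q\|r^{m}$, and its
coefficient of $\omega_{j}^{m}$ is $Q(x_{j})$. By Parseval's identity,
$\sum_{j}|Q(x_{j})|^{2}\leq\|Q\|^{2}r^{2m}$. Hence (\ref{disj}), and with it
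(2), holds for all polynomials and all radii.

Now let $F=\sum_{m}Q_{m}$ be the Taylor series at $0$, which converges at every
point of $B_{R}(0)$. Fix $r<r^{\prime}<R$. We claim that
\begin{equation}\label{array}
\sup_{m,k}|Q_{m}(r^{\prime}e_{k})|<\infty.
\end{equation}
This array is bounded for each fixed $m$ and for each fixed $k$. So if the claim
fails, there are an infinite set $I_{0}$ and integers $m(k)\rightarrow\infty$,
$k\in I_{0}$, with $|Q_{m(k)}(r^{\prime}e_{k})|\geq2$. Put $y_{0}=0$. Given
$y_{i-1}$ and $I_{i-1}$, let $k_{i}=\min I_{i-1}$. The polynomial
$\omega\mapsto Q_{m(k_{i})}(y_{i-1}+\omega r^{\prime}e_{k_{i}})$ has leading
coefficient $Q_{m(k_{i})}(r^{\prime}e_{k_{i}})$. By the Cauchy estimate there is
therefore $|\omega_{i}|=1$ such that
\[
y_{i}=y_{i-1}+\omega_{i}r^{\prime}e_{k_{i}}\qquad\text{satisfies}\qquad
|Q_{m(k_{i})}(y_{i})|\geq2.
\]
Apply (2) to the polynomial $Q_{m(k_{i})}(y_{i}+\cdot)$. We get an infinite set
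$I_{i}\subset I_{i-1}\setminus\{k_{i}\}$ such that
$|Q_{m(k_{i})}(y_{i}+x)|\geq1$ for all $x$ supported in $I_{i}$ with
$\|x\|\leq r^{\prime}$. The vector $y=\sum_{i}\omega_{i}r^{\prime}e_{k_{i}}$ has
norm $r^{\prime}$, and $y-y_{i}$ is supported in $I_{i}$. Hence
$|Q_{m(k_{i})}(y)|\geq1$ for all $i$, contrary to the convergence of
$\sum_{m}Q_{m}(y)$. This proves (\ref{array}).

Since $Q_{m}(e_{k})\rightarrow0$ for each $m\geq1$, (\ref{array}) and dominated
convergence give $\sum_{m\geq1}|Q_{m}(e_{k})|r^{m}\rightarrow0$, which implies
(1). Finally, for $x_{j}$ as in (\ref{disj}), apply (1) to the function
$\zeta\mapsto F(\sum_{j}\zeta_{j}x_{j}/r)$, which is holomorphic on $B_{R}(0)$.
This gives (\ref{disj}), and so (2), in general. $\square$

\begin{lemma}\label{main}
Let $\lambda$ be a bounded sequence, $a\in\li$ and $R>\rho$. If a $C^{1}$
function $s$ on $B_{R}(a)$ satisfies $\db s=sf_{\lambda}$ and $s(a)\neq0$, then
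$\lambda_{k}\rightarrow0$.
\end{lemma}

\noindent\textbf{Proof.} Fix an integer $k_{1}\geq\max\{k_{0},\|a\|\}$, and let
$k\geq k_{1}$. In the directions of $E_{k}$ the form $f_{\lambda}$ agrees with
$\lambda_{k}\db g_{k}$. Consequently
\[
H_{k}(z)=s(a+z)\exp\Bigl(-\lambda_{k}g_{k}(a+z)+\lambda_{k}\sum_{v\in\N_{k}(a)}
T_{v}(a+z)\Bigr)
\]
is holomorphic for $z\in E_{k}$, $\|z\|<R$, and $H_{k}(0)\neq0$. Let $P_{k}$ be
the $k$-homogeneous term of the Taylor series of $\log(H_{k}/H_{k}(0))$ at $0$.
Parts (2) and (3) of Lemma \ref{code} provide
$v_{k}\in V_{k}\setminus\N_{k}(a)$ with
\begin{equation}\label{lower}
\bigl|\lambda_{k}\rho^{-k}c_{v_{k}}+P_{k}(v_{k})\bigr|\geq|\lambda_{k}|\rho^{-k}.
\end{equation}

Put $S_{k}=\N_{k}(a)\cup\{v_{k}\}$ for $k\geq k_{1}$, and $S_{k}=\emptyset$
otherwise. Then $S$ is admissible. Define a linear contraction
$A:\li\rightarrow\li$ by $A\zeta=\sum_{k\geq k_{1}}\zeta_{k}v_{k}$. For
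$k\geq k_{1}$ and $v\in V_{k}\setminus S_{k}$, Lemma \ref{code} (1) gives
\[
|\langle a+A\zeta,v\rangle|\leq\frac{1}{k}+\frac{\|\zeta\|}{2k^{4}},
\]
so $a+A\zeta\in Y_{S}$ for every $\zeta\in\li$. By Lemma \ref{local} (3), the
function $s\exp(-u_{S}^{\lambda})$ is holomorphic on
$B_{R}(a)\cap(Y_{S}+B_{1}(0))$. Therefore
\[
F(\zeta)=s(a+A\zeta)\exp\bigl(-u_{S}^{\lambda}(a+A\zeta)\bigr)
\]
is holomorphic on the whole ball $B_{R}(0)\subset\li$, and $F(0)\neq0$.

Moving from $a$ to $a+\tau v_{k}$ changes only the $k$-th term of
$u_{S}^{\lambda}$. Thus, for $k\geq k_{1}$ and $|\tau|<R$,
\[
\frac{F(\tau e_{k})}{F(0)}=\frac{H_{k}(\tau v_{k})}{H_{k}(0)}\,
\exp\bigl(\lambda_{k}T_{v_{k}}(a+\tau v_{k})-\lambda_{k}T_{v_{k}}(a)\bigr).
\]
Here $T_{v_{k}}(a+\tau v_{k})=c_{v_{k}}\rho^{-k}(\langle a,v_{k}\rangle
+\tau)^{k}$. Taking logarithms near $\tau=0$, we find that the coefficient of
$\tau^{k}$ in $\log(F(\tau e_{k})/F(0))$ is
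\[
P_{k}(v_{k})+\lambda_{k}\rho^{-k}c_{v_{k}}.
\]
On the other hand, $F(\tau e_{k})/F(0)\rightarrow1$ uniformly for
$|\tau|\leq\rho$, by Lemma \ref{dineen} (1). For large $k$ its principal
logarithm is then holomorphic near this closed disc, and bounded on it by a
number $\varepsilon_{k}\rightarrow0$. By the Cauchy estimate the coefficient
above has modulus at most $\varepsilon_{k}\rho^{-k}$. Comparing with
(\ref{lower}), we get $|\lambda_{k}|\leq\varepsilon_{k}$. $\square$

\medskip

\noindent\textbf{Proof of Theorem \ref{form}.} Let $f=f_{\lambda}$ with
$\lambda=(1,1,\ldots)$. Part (1) follows from Lemma \ref{local}, applied to a
countable dense subset of $Y$. Suppose that $\db s=sf$ on a ball of radius
$10^{7}$. By Lemma \ref{main}, $s$ vanishes at all points within distance $1$ of
the centre. Locally $s$ is the product of a holomorphic function and $e^{u}$,
where $u$ is a local primitive of $f$. So $s=0$ by the identity theorem. The
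last assertion follows on taking $s=e^{u}$. $\square$

\medskip

\noindent\textbf{Proof of Theorem \ref{AB}.} Let $\varepsilon>0$ and
$R=10^{7}$. Choose an isomorphic embedding $J:\li\rightarrow X$ with
$\|J\|\leq\varepsilon/(2R)$. Extending the coordinates of $J^{-1}$ by the
Hahn--Banach theorem, we obtain a bounded operator $\pi:X\rightarrow\li$ with
$\pi J$ equal to the identity.

For each $a\in\li$ fix an admissible $S$ with $a\in Y_{S}$, and write
$u_{a}^{\lambda}$ for the restriction of $u_{S}^{\lambda}$ to $B_{1}(a)$. The
functions
\[
h_{ab}^{\lambda}=(u_{a}^{\lambda}-u_{b}^{\lambda})\circ\pi
\]
form a holomorphic cocycle for the covering of $X$ by the sets
$W_{a}=\pi^{-1}(B_{1}(a))$, and they depend linearly on $\lambda$. Let
$L_{\lambda}$ be the holomorphic line bundle whose sections are the families
$(s_{a})$ with $s_{b}=\exp(h_{ab}^{\lambda})s_{a}$. It has the nowhere vanishing
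real analytic section $(\exp(-u_{a}^{\lambda}\circ\pi))$.

Suppose that $\lambda\notin c_{0}$, and that $(s_{a})$ is a holomorphic section
of $L_{\lambda}$ over a ball $B_{\varepsilon}(x_{0})$. The functions
$s_{a}\exp(u_{a}^{\lambda}\circ\pi)$ agree on overlaps, and so define a function
$s$ on this ball. For $x\in B_{\varepsilon/2}(x_{0})$, the affine map
$\sigma(z)=x+J(z-\pi x)$ sends $B_{R}(\pi x)$ into $B_{\varepsilon}(x_{0})$, and
$\pi\sigma(z)=z$. Hence $\db(s\circ\sigma)=(s\circ\sigma)f_{\lambda}$, and Lemma
\ref{main} gives $s(x)=0$. By the identity theorem the section is zero. This
proves (2), with $L=L_{(1,1,\ldots)}$, because $L^{j}=L_{(j,j,\ldots)}$.

For (1), choose $\varepsilon$ so that $\Omega$ contains a ball of radius
$\varepsilon$. If the class of $(h_{ab}^{\lambda})$ restricts to zero in
$H^{1}(\Omega,\Hol)$, then $L_{\lambda}$ is holomorphically trivial over
$\Omega$, and so $\lambda\in c_{0}$. We thus have a linear map
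$\li\rightarrow H^{1}(X,\Hol)\rightarrow H^{1}(\Omega,\Hol)$ with kernel
contained in $c_{0}$. Its range has dimension at least
$\dim(\li/c_{0})=2^{\aleph_{0}}$. $\square$

\medskip

\noindent\textbf{Proof of Corollary \ref{seq}.} If $\sum_{j}x_{j}e_{j}$
converges in norm for each $x\in X$, then the unit vectors are an unconditional
basis, and (a), (b), (c) all hold by the theorem of \cite{L2} stated in the
introduction. Otherwise there are $x\in X$, $\delta>0$, and restrictions $y_{i}$
of $x$ to disjoint finite intervals with $\|y_{i}\|\geq\delta$. For
$\zeta\in\li$ the coordinatewise sum $\sum_{i}\zeta_{i}y_{i}$ then belongs to
$X$, with norm between $\delta\|\zeta\|$ and $\|x\|\|\zeta\|$. So $X$ contains
$\li$, and (a), (b), (c) all fail by Theorem \ref{AB}. $\square$

\subsection{The ideal sheaf of a point}

We use only the following part of the definition of cohesiveness in \cite{LP}.
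If the ideal sheaf $\mathcal{J}\subset\Hol$ of a point $b$ is cohesive, then
there are a neighbourhood $W$ of $b$, a Banach space $Z$, and a holomorphic map
$\Phi:W\rightarrow Z^{\ast}$ with $\Phi(b)=0$, such that over every pseudoconvex
open $U\subset W$ each section of $\mathcal{J}$ has the form
$x\mapsto\Phi(x)h(x)$, with $h:U\rightarrow Z$ holomorphic. We contradict this
with a domain in the spirit of \cite{J}. Lemma \ref{dineen} takes the place of
dependence on countably many coordinates.

For $x\in\li$ put
\[
p(x)=\limsup_{j}|x_{j}|,\qquad d(x)=8\limsup_{j}|x_{j}(1-x_{j})|,
\]
and
\[
M(x)=
\begin{cases}
\max\{d(x),1\} & \text{if }p(x)\leq1/2,\\
\max\{d(x),1/2\} & \text{if }p(x)>1/2.
\end{cases}
\]
Since $d$ is the norm of a holomorphic map into $\li/c_{0}$, it is continuous
and $\log d$ is plurisubharmonic. If $p(x)=1/2$, then $d(x)\geq2$, so that $M=d$
near $x$. Hence $\log M$ is continuous and plurisubharmonic. Note that $M=1$ on
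$c_{0}$, whereas $M(x)=1/2$ if $x$ differs from the indicator function of an
infinite set by an element of $c_{0}$. The set
\[
U=\{(x,w)\in\li\times\C:\|x\|<2,\ |w|M(x)<1\}
\]
is bounded, open and pseudoconvex. It contains $(0,w)$ exactly when $|w|<1$.

\begin{lemma}\label{hartogs}
If $h$ is a holomorphic map from $U$ into a Banach space $Z$, then $h(0,\cdot)$
extends holomorphically to a disc of radius greater than $1$ about the origin.
\end{lemma}

\noindent\textbf{Proof.} Write $h(x,w)=\sum_{m}h_{m}(x)w^{m}$, with $h_{m}$
holomorphic on $B_{2}(0)$, and let $\gamma(x)=\limsup_{m}\|h_{m}(x)\|^{1/m}$.
Then $\gamma\leq M$. We must show that $\gamma(0)<1$, so suppose that
$\gamma(0)=1$.

Let $y$ be finitely supported with $\|y\|\leq1$ and $\gamma(y)=1$, and let $k$
lie outside its support. The functions
$\tau\mapsto m^{-1}\log\|h_{m}(y+\tau e_{k})\|$ are subharmonic, or identically
$-\infty$, for $|\tau|<2$. They are uniformly bounded above for $|\tau|\leq1$,
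because $h$ is bounded on the compact set of points $(y+\tau e_{k},w)$ with
$|\tau|\leq1$, $|w|\leq1/2$. The sub-mean value inequality and Fatou's lemma
give
\[
0=\log\gamma(y)\leq\frac{1}{2\pi}\int_{0}^{2\pi}\log\gamma(y+e^{i\theta}e_{k})
\,d\theta.
\]
The integrand is nonpositive, since $M=1$ on $c_{0}$. Therefore
\begin{equation}\label{ae}
\gamma(y+\omega e_{k})=1\qquad\text{for almost every }\omega\text{ with }
|\omega|=1.
\end{equation}

Start with $y_{0}=0$, $m_{0}=0$ and $I_{0}=\mathbb{N}$. Suppose that $y_{i-1}$
is finitely supported, $\|y_{i-1}\|\leq1$, $\gamma(y_{i-1})=1$, and $I_{i-1}$ is
an infinite set disjoint from its support. Choose $m_{i}>m_{i-1}$ and a unit
functional $z^{\ast}\in Z^{\ast}$ with
$|z^{\ast}h_{m_{i}}(y_{i-1})|>(3/4)^{m_{i}}$. The function
$x\mapsto z^{\ast}h_{m_{i}}(y_{i-1}+\mathbf{1}_{I_{i-1}}x)$ is holomorphic on
$B_{2}(0)$. So Lemma \ref{dineen} (2) gives an infinite
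$I^{\prime}\subset I_{i-1}$ such that
\begin{equation}\label{stay}
\|h_{m_{i}}(y_{i-1}+x)\|>(3/4)^{m_{i}}\quad\text{if }\|x\|\leq1\text{ and }x
\text{ is supported in }I^{\prime}.
\end{equation}
Let $k_{i}=\min I^{\prime}$ and $I_{i}=I^{\prime}\setminus\{k_{i}\}$. By
(\ref{ae}) there is $|\omega_{i}|=1$, with $|\omega_{i}-1|<1/i$, such that
$y_{i}=y_{i-1}+\omega_{i}e_{k_{i}}$ satisfies $\gamma(y_{i})=1$. This completes
the inductive step.

Put $y=\sum_{i}\omega_{i}e_{k_{i}}$. Applying (\ref{stay}) to $x=y-y_{i-1}$ for
each $i$, we get $\gamma(y)\geq3/4$. But $\omega_{i}\rightarrow1$, so
$M(y)=1/2$, contrary to $\gamma\leq M$. $\square$

\medskip

\noindent\textbf{Proof of Theorem \ref{ideal}.} Identify $\li\times\C$ with
$\li$. After a translation the point is $b=(0,1)$. Suppose that $W$, $Z$ and
$\Phi$ are as above. As $U$ is bounded, the pseudoconvex set
$U_{\delta}=b+\delta(U-b)$ lies in $W$ for some $\delta>0$. It does not contain
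$b$, so the constant $1$ is a section of $\mathcal{J}$ over it. Hence
$\Phi h=1$ for some holomorphic $h:U_{\delta}\rightarrow Z$. By Lemma
\ref{hartogs}, transported to $U_{\delta}$, the vectors $h(0,t)$ remain bounded
as $t$ increases to $1$. Since $\Phi(0,t)\rightarrow\Phi(b)=0$, this is a
contradiction. $\square$

\end{document}
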